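\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{mcor}{Corollary}
\newtheorem*{klem}{Key Lemma}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\bi}{{\bf i}}
\newcommand{\bj}{{\bf j}}
\newcommand{\bk}{{\bf k}}
\newcommand{\be}{{\bf e}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title{Nonhomogeneous $\DD$-affine Varieties\\ in Positive Characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g=(g_0:g_1:g_2)$ be a bijective endomorphism of $\PP^2$ over an
algebraically closed field of characteristic $p>0$, and let $L$ be a line
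bundle on the smooth threefold
$X=\{\sum g_i(x)y_i=0\}\subset\PP^2\times\PP^2$. We prove that
\begin{itemize}
\item[(1)] the higher cohomology of every $\DD_L$-module vanishes if and only
if $L\otimes\omega_X^{-1}$ is ample,
\item[(2)] $X$ is $\DD_L$-affine if and only if, in addition, $L$ is nef.
\end{itemize}
Here $\DD_L$ is the sheaf of all differential operators on $L$. For $p=2$ this
gives a smooth projective $\DD$-affine threefold whose automorphism group is
not transitive. Thus the question whether every smooth projective
$\DD$-affine variety is a flag variety has a negative answer. The same
question for twisted operators has a negative answer in every positive
characteristic.
\end{abstract}

\section{Introduction}\label{intro}

The subject of this paper is the converse of the Beilinson-Bernstein theorem.
Let $V$ be a smooth projective variety over an algebraically closed field
$\Bbbk$, and let $\DD$ be Grothendieck's sheaf of differential operators on
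$V$. For a line bundle $L$ put $\DD_L=L\otimes\DD\otimes L^{-1}$. Modules over
these sheaves are left modules which are quasi-coherent over $\OO_V$. One
calls $V$ {\it $\DD_L$-affine} if every $\DD_L$-module is generated by its
global sections and has no higher cohomology, and {\it $\DD$-affine} if this
holds for $L=\OO_V$. In characteristic zero all flag varieties $G/P$ are
$\DD$-affine [BB]. It is an old question, studied over fields of any
characteristic in [T], [Ru] and [L2], whether there are any other smooth
projective $\DD$-affine varieties. The introduction to [L2] records that no
other example was known.

Over $\mathbb{C}$ the recent preprints [P1] and [P2] show that a smooth
projective $\DD$-affine variety is Fano with nef tangent bundle. This reduces
the question to the Campana-Peternell conjecture, a proof of which has been
announced in [P3]. In characteristic $p$ the known results point the same way.
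Thomsen [T] showed that a smooth projective $\DD$-affine toric variety is a
product of projective spaces. The only smooth projective $\DD$-affine surfaces
are $\PP^2$ and $\PP^1\times\PP^1$, by Rumynin [Ru] if the surface is rational
and by Langer [L2] if $p>7$. Among flag varieties, projective spaces and
$SL_3/B$ are $\DD$-affine [Ha], and so are quadrics of odd dimension
$n\leq p$ [L1]. The Grassmannian $Gr(2,5)$ is not [KL], and for $p\geq3$
neither are the quadrics of even dimension at least four [Ra].

We show that in characteristic two the answer is nevertheless negative. The
language of $\Z^m$-algebras and Morita contexts used below follows Musson's
work [Mu] on Kleinian singularities, which builds
on that of Gordon and Stafford [GS]. In [Mu] a single algebra is studied
together with all of its shifts by the Picard group. The bimodules between the
shifts are assembled into a $\Z^m$-algebra, which is compared with a
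multi-homogeneous coordinate ring, and a dominance condition ensures that
these bimodules are Morita equivalences. Shift bimodules arise here for the following
reason. A purely inseparable cover changes the ring of global differential
operators. However if the coordinate ring of the cover is free over that of
the base, the new ring is a ring of matrices whose entries lie in the shift
bimodules of the base. One then has to check that the shifts which occur are
dominant.

From now on $\Bbbk$ has characteristic $p>0$. Let $g_0,g_1,g_2$ be forms of
degree $d\geq1$ in $x_0,x_1,x_2$ which have no common zero and define a
bijective morphism $g:\PP^2\longrightarrow\PP^2$. Such a morphism need not be
a Frobenius map in any coordinates. For instance if $d=p^r$ with $r\geq1$ we
can take
\begin{equation}\label{tri}
g=(x_0^d+x_1x_2^{d-1}\,:\,x_1^d\,:\,x_2^d).
\end{equation}
Define
\[ X_g=\{(x,y)\in\PP^2\times\PP^2\;|\;g_0(x)y_0+g_1(x)y_1+g_2(x)y_2=0\}.\]
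We call a line bundle $L$ on a smooth projective variety $V$ {\it dominant} if
$L\otimes\omega_V^{-1}$ is ample. We call $V$ {\it homogeneous} if its
automorphism group is transitive on closed points. Thus quotients by
nonreduced parabolic subgroup schemes count as homogeneous, while the term
flag variety is reserved for reduced ones.

\begin{mthm}
The variety $X_g$ is a smooth projective threefold. Let $L$ be a line bundle
on it.\\
(1) Every $\DD_L$-module has vanishing higher cohomology if and only if $L$ is
dominant.\\
(2) $X_g$ is $\DD_L$-affine if and only if $L$ is dominant and nef. In
particular $X_g$ is $\DD$-affine if and only if $d\leq2$.\\
(3) If $d>1$ and the differential of $g$ is not identically zero, then $X_g$
is not homogeneous.
\end{mthm}

\begin{mcor}
(1) If $p=2$, the threefold
\begin{equation}\label{ex}
(x_0^2+x_1x_2)y_0+x_1^2y_1+x_2^2y_2=0
\end{equation}
in $\PP^2\times\PP^2$ is smooth and $\DD$-affine, it is not homogeneous, and
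its tangent bundle is not nef. The same is true of its product with any
projective space.\\
(2) For every $p$ there are infinitely many smooth projective threefolds which
are $\DD_L$-affine for some $L$, and are neither homogeneous nor Fano.
\end{mcor}

For $p=2$ we also find a $\DD$-affine fivefold of Picard number one which is
not a flag variety (Theorem \ref{five}). We do not know an untwisted
counterexample when $p$ is odd.

The proof is arranged in four steps. In Section \ref{cov} we write $X_g$ as an
inseparable cover of the flag variety $Y=SL_3/B$, and decompose the direct
images of line bundles by means of a Poincar\'e series. Section \ref{ZA} gives
two conditions on a $\Z^m$-algebra of differential operators which together
imply $\DD_L$-affinity. The splitting argument used there is that of [BB]. In
Section \ref{me} we work out the Morita theory for all dominant line bundles
on $Y$. For the trivial bundle this recovers the theorem of Haastert, but we
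also need the dominant bundles which are not nef. The results are transferred
to $X_g$ in Section \ref{pf}. The principle that bijective morphisms lead to
Morita equivalences between rings of differential operators is well known, see
[SS], [BN], and for the Frobenius map [Ha].

\section{Inseparable Covers of the Flag Threefold.}\label{cov}

Let $Y\subset\PP^2\times\PP^2$ be the threefold $u_0y_0+u_1y_1+u_2y_2=0$. This
is $X_g$ for $g$ the identity. Put $X=X_g$. On both $X$ and $Y$ we write
$\pi_1,\pi_2$ for the two projections and $\OO(a,b)$ for
$\pi_1^*\OO(a)\otimes\pi_2^*\OO(b)$. The map
\[ f:X\longrightarrow Y,\qquad f(x,y)=(g(x),y)\]
is the base change of $g$ along $\pi_1:Y\longrightarrow\PP^2$. Hence $f$ is
bijective, and $\pi_1:X\longrightarrow\PP^2$ is the projectivization of a
vector bundle of rank two. In particular $X$ is a smooth projective threefold,
and $\Pic X$ is free on $\OO(1,0)$ and $\OO(0,1)$.

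The $g_i$ are linearly independent, since any two of them have a common zero.
So $\pi_2$ is flat, and its fibre over $y$ is the plane curve
$C_y=g^{-1}(\ell_y)$ of degree $d$, where $\ell_y$ is the line
$\sum u_iy_i=0$. By restricting to the fibres of the two projections we see
that $\OO_X(a,b)$ is nef exactly when $a,b\geq0$, and ample exactly when
$a,b>0$. Adjunction gives $\omega_X=\OO_X(d-3,-2)$. Therefore
\begin{equation}\label{dom}
\OO_X(a,b)\mbox{ is dominant}\quad\Longleftrightarrow\quad
a\geq d-2\;\mbox{ and }\;b\geq-1 .
\end{equation}
On $Y$ the condition is $a,b\geq-1$.

Define integers $m_j$, for $j\in\Z$, by
\[ \sum_j m_jt^j=(1+t+\cdots+t^{d-1})^3 .\]
Thus $m_j\neq0$ if and only if $0\leq j\leq3d-3$.

\begin{lem}\label{push}
We have
\[ f_*\OO_X(a,b)\cong\bigoplus_{c\in\Z}\OO_Y(c,b)^{\oplus m_{a-dc}}.\]
If $\OO_X(a,b)$ is dominant, every summand is dominant. If $\OO_X(a,b)$ is
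nef, at least one summand is nef.
\end{lem}

\begin{proof}
The $g_i$ form a regular sequence. So $\Bbbk[x_0,x_1,x_2]$ is a graded free
module over $\Bbbk[g_0,g_1,g_2]$, and a homogeneous basis has Poincar\'e
series $(1-t^d)^3/(1-t)^3$. The sheaf $g_*\OO(a)$ corresponds to the graded
module $\bigoplus_j\Bbbk[x]_{a+dj}$, in which a basis element of degree $a-dc$
contributes a summand $\OO(c)$. The formula follows by flat base change and
the projection formula.

If $a\geq d-2$ and $c\leq-2$, then $a-dc\geq3d-2$, so $m_{a-dc}=0$. If
$a\geq0$ and $c=\lfloor a/d\rfloor$, then $c\geq0$ and $0\leq a-dc\leq d-1$,
so $m_{a-dc}\neq0$.
\end{proof}

For example when $d=2$ we have $f_*\OO_X\cong\OO_Y\oplus\OO_Y(-1,0)^{\oplus3}$.

\begin{lem}\label{nonhom}
If $d>1$ and the differential of $g$ is not identically zero, then $X$ is not
homogeneous.
\end{lem}

\begin{proof}
An automorphism of $X$ preserves the nef cone, so it permutes $\OO(1,0)$ and
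$\OO(0,1)$. It cannot interchange them, because it fixes $\omega_X$ and
$d-3\neq-2$. The morphism $\pi_2$ is given by the complete linear system of
$\OO_X(0,1)$, since $H^1(\PP^2\times\PP^2,\OO(-d,0))=0$. Hence every
automorphism preserves the set $\Sigma$ of points at which $\pi_2$ is not
smooth.

A point $(x,y)$ lies in $\Sigma$ if and only if $C_y$ is singular at $x$, that
is, if and only if the image of the differential of $g$ at $x$ is tangent to
$\ell_y$. As $g$ is bijective of degree $d^2>1$, it is inseparable, and its
differential is nowhere surjective. So $\Sigma$ is nonempty. If the
differential is nonzero at $x$, some line through $g(x)$ is not tangent to its
image. So $\Sigma\neq X$.
\end{proof}

\section{$\Z^m$-algebras of Differential Operators.}\label{ZA}

Let $V$ be a smooth projective variety. We write $F$ for the absolute
Frobenius map of any variety, and $q=p^e$. If $E,E'$ are vector bundles on
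$V$, let $B(E',E)$ be the space of global differential operators from $E$ to
$E'$. A map of sheaves is a differential operator if and only if it is linear
over the subsheaf $\OO_V^q$ of $q$th powers for some $q$, see [Ha]. Thus
\begin{equation}\label{B}
B(E',E)=\bigcup_{e\geq0}\Hom_{\OO_V}(F^e_*E,F^e_*E').
\end{equation}
Composition of operators gives a Morita context
\[ \left[\begin{array}{cc} B(E',E') & B(E',E)\\ B(E,E') & B(E,E)
\end{array}\right].\]
Products of spaces of operators denote the linear span of the composites. We
write $E\prec E'$ if the identity of $E$ lies in $B(E,E')B(E',E)$. This
relation is transitive. It holds if $F^e_*E$ is a direct summand of a sum of
copies of $F^e_*E'$ for some $e\geq0$. If $E_1\prec E'$ and $E_2\prec E'$,
then $E_1\oplus E_2\prec E'$.

Let $M$ be a $\DD$-module and $P\in B(E',E)$. In local trivializations $P$ is
a matrix with entries in $\DD$, and this matrix acts on columns of sections of
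$M$. We obtain a $\Bbbk$-linear map of sheaves
\[ P_M:E\otimes_{\OO_V}M\longrightarrow E'\otimes_{\OO_V}M,\]
which does not depend on the trivializations. The assignment $P\mapsto P_M$
respects sums and composition, and $P_M=P\otimes1$ if $P$ is $\OO_V$-linear.
In particular differential operators act on the groups $H^t(V,E\otimes M)$.

\begin{lem}\label{same}
Let $f:V\longrightarrow W$ be a bijective morphism of smooth projective
varieties. For vector bundles $E,E'$ on $V$, the sheaves $f_*E,f_*E'$ are
vector bundles and
\[ B(E',E)=B(f_*E',f_*E),\]
compatibly with composition.
\end{lem}

\begin{proof}
The map $f$ is a finite homeomorphism, and it is flat because $V$ and $W$ are
smooth. The extension of function fields has separable degree one. As $W$ is
normal, it follows that $\OO_V^{q_0}\subseteq\OO_W\subseteq\OO_V$ for some
power $q_0$ of $p$. So a map is $\OO_V^q$-linear for some $q$ if and only if
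it is $\OO_W^q$-linear for some $q$.
\end{proof}

Now fix globally generated line bundles $L_1,\ldots,L_m$ on $V$ whose tensor
product is ample. For $\bi\in\Z^m$ put
$L(\bi)=L_1^{i_1}\otimes\cdots\otimes L_m^{i_m}$, and let
$\be_1,\ldots,\be_m$ be the standard basis of $\Z^m$. The notation
$\bi\geq\bj$ means $\bi-\bj\in\NN^m$. Set
\[ S_\bi=H^0(V,L(\bi)),\qquad B(\bi,\bj)=B(L(\bi),L(\bj)),\qquad
U_\bi=B(\bi,\bi).\]
As in [Mu, Section 4], for $\bk\in\Z^m$ we form the $\Z^m$-algebra
\[ R(\bk)=\bigoplus_{\bi\geq\bj\geq\bk}B(\bi,\bj).\]
Multiplication by a section is an operator of order zero, so
$S_{\bi-\bj}\subseteq B(\bi,\bj)$. Thus $R(\bk)$ contains the $\Z^m$-algebra
of the multi-homogeneous coordinate ring $\bigoplus_{\bi\geq0}S_\bi$.

We say that $R(\bk)$ is {\it Morita} if $L(\bi)\prec L(\bj)$ for all
$\bi,\bj\geq\bk$. In this case each $B(\bi,\bj)$ gives a Morita equivalence
between $U_\bi$ and $U_\bj$. Since $\DD$ is not noetherian, we cannot pass to
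associated graded rings as in [Mu], and we relate $R(\bk)$ to the coordinate
ring by a second condition. We say that $R(\bk)$ is {\it split} if
\begin{equation}\label{split}
1\in B(\bi,\bi+\be_r)\,S_{\be_r}\qquad
\mbox{for all }\bi\geq\bk\mbox{ and }1\leq r\leq m .
\end{equation}
If $1=\sum P_\nu s_\nu$ is such an expression, we can insert a similar
expression for the identity of $L(\bi+\be_r)$ between $P_\nu$ and $s_\nu$. By
induction, (\ref{split}) implies
\begin{equation}\label{split2}
1\in B(\bk,\bj)\,S_{\bj-\bk}\qquad\mbox{for all }\bj\geq\bk .
\end{equation}

\begin{thm}\label{crit}
Put $L=L(\bk)$.\\
(1) If $R(\bk)$ is split, then every $\DD_L$-module has vanishing higher
cohomology.\\
(2) If $R(\bk)$ is split and Morita, then $V$ is $\DD_L$-affine.
\end{thm}

\begin{proof}
Every $\DD_L$-module has the form $L\otimes M$ for a $\DD$-module $M$.

(1) Let $c\in H^t(V,L\otimes M)$ with $t>0$. Cohomology commutes with direct
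limits, so $c$ comes from $H^t(V,L\otimes M_0)$ for a coherent
$\OO_V$-submodule $M_0$ of $M$. By Serre vanishing there is $\bj\geq\bk$ with
$H^t(V,L(\bj)\otimes M_0)=0$. Then $sc=0$ for every $s\in S_{\bj-\bk}$, and
(\ref{split2}) gives $c=0$.

(2) Suppose $M\neq0$. Then $H^0(V,L(\bi)\otimes M)\neq0$ for some
$\bi\geq\bk$. Since $L(\bi)\prec L$, the identity map of this group factors
through a sum of copies of $H^0(V,L\otimes M)$. So every nonzero
$\DD_L$-module has a nonzero global section. Now let $N$ be a $\DD_L$-module
and $N'$ the submodule generated by $H^0(V,N)$. By (1) we have $H^1(V,N')=0$,
so $H^0(V,N/N')=0$. Hence $N=N'$.
\end{proof}

\section{Morita Theory for the Flag Threefold.}\label{me}

We use two published results. The first is the splitting criterion of Horrocks
[Ho]: a vector bundle $E$ on $\PP^n$ with $H^i(\PP^n,E(j))=0$ for $0<i<n$ and
all $j$ is a direct sum of line bundles. The second is the theorem of Andersen
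[A] and Haboush [Hb] on the Steinberg weight, which for $SL_3$ states that
\begin{equation}\label{St}
F^e_*\OO_Y(q-1,q-1)\cong\OO_Y^{\oplus q^3}.
\end{equation}
We write $H^i(a,b)$ for $H^i(Y,\OO(a,b))$. By the projection formula
\begin{equation}\label{proj}
F^e_*\OO(a,b)\otimes\OO(s,t)\cong F^e_*\OO(a+qs,b+qt),
\end{equation}
and the cohomology of this sheaf is $H^i(a+qs,b+qt)$.

\begin{lem}\label{coh}
Assume that $b\geq-1$.\\
(1) $H^3(a,b)=0$ for all $a$, and $H^1(a,b)=H^2(a,b)=0$ if $a\geq-1$.\\
(2) For fixed $b$ and $a\ll0$ we have $H^0(a,b)=H^1(a,b)=0$.\\
(3) If $a\geq-q-1$ and $b\geq q-1$ for some $q=p^e$, then $H^2(a,b)=0$.\\
The same statements hold with the two coordinates interchanged.
\end{lem}

\begin{proof}
If $t\geq-2$, the only possible higher cohomology group of $\OO(s,t)$ on
$\PP^2\times\PP^2$ is $H^2(\PP^2,\OO(s))\otimes H^0(\PP^2,\OO(t))$, in degree
two. It is zero if also $s\geq-2$. Hence the sequence
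\[ 0\longrightarrow\OO_{\PP^2\times\PP^2}(a-1,b-1)\longrightarrow
\OO_{\PP^2\times\PP^2}(a,b)\longrightarrow\OO_Y(a,b)\longrightarrow0\]
gives (1). It also gives a surjection
\begin{equation}\label{onto}
H^2(\PP^2,\OO(a))\otimes H^0(\PP^2,\OO(b))\longrightarrow H^2(a,b),
\end{equation}
which commutes with multiplication by forms in $u$ and $y$.

For (2), note that $R^1\pi_{1*}\OO(0,b)=0$ and that $E=\pi_{1*}\OO(0,b)$ is
locally free. So $H^i(a,b)=H^i(\PP^2,E(a))$, and we can apply Serre duality
and Serre vanishing.

For (3), multiplication by $u_0^{a+q+1}$ maps $H^2(\PP^2,\OO(-q-1))$ onto
$H^2(\PP^2,\OO(a))$, because the dual map is injective. Also every monomial of
degree $b$ in $y$ is a multiple of one of degree $q-1$. By (\ref{onto}),
$H^2(a,b)$ is therefore spanned by multiples of elements of $H^2(-q-1,q-1)$.
By (\ref{St}) and (\ref{proj}) the latter group is a sum of copies of
$H^2(-2,0)$, and this is zero by (\ref{onto}).
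\end{proof}

We treat projective space at the same time as $Y$. The monomials with all
exponents less than $q$ form a basis of a polynomial ring over its subring of
$q$th powers. So on $\PP^n$ the bundle $F^e_*\OO(c)$ is a direct sum of line
bundles, and
\begin{equation}\label{Pn}
\OO(s)\mbox{ occurs in }F^e_*\OO(c)\quad\Longleftrightarrow\quad
0\leq c-qs\leq(n+1)(q-1).
\end{equation}

\begin{klem}
Let $W$ be $Y$ or $\PP^n$, and let $L,L'$ be dominant line bundles on $W$. If
$e$ is large enough, then
\[ \Ext^i_W(F^e_*L,F^e_*L')=0\qquad\mbox{for all }i>0.\]
\end{klem}

\begin{proof}
On $\PP^n$ the bundle $\OO(c)$ is dominant when $c\geq-n$. If also $q>c$, then
(\ref{Pn}) forces $-n\leq s\leq0$. There are no higher extensions between
these line bundles, so the result holds for $\PP^n$.

Now let $W=Y$, $L=\OO(a,b)$ and $L'=\OO(a',b')$, where $a,b,a',b'\geq-1$. Put
$G=F^e_*L$, $T=F^e_*L'$ and $\pi=\pi_1$. We take $q>\max(a,b)$, and so large
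that Lemma \ref{coh} (2) gives
\begin{equation}\label{large}
H^0(a+qj,b)=H^1(a+qj,b)=0\quad\mbox{for }j<0,\qquad H^1(a,b-q)=0 .
\end{equation}
By (\ref{proj}) we have $\Ext^i(\OO(s,t),T)=H^i(a'-qs,b'-qt)$. So parts (1)
and (3) of Lemma \ref{coh} show that
\begin{align}
\Ext^i(\OO(s,t),T)&=0\qquad\mbox{for }i\geq1\mbox{ and }s,t\leq0,\label{v1}\\
\Ext^i(\OO(1,-1),T)&=0\qquad\mbox{for }i\geq2.\label{v2}
\end{align}
We shall build $G$ out of these line bundles.

Since $F$ is finite and commutes with $\pi$, we have
$R^i\pi_*(G(0,t))=F^e_*R^i\pi_*\OO(a,b+qt)$. As $b\geq-1$ and $b-q\leq-1$, it
follows that $R^1\pi_*G=0$, that $\pi_*(G(0,-1))=0$, and that
$R^1\pi_*(G(0,-1))$ is locally free. By cohomology and base change, on each
fibre $C\cong\PP^1$ of $\pi$ we have $H^1(C,G|_C)=0$ and $H^0(C,G|_C(-1))=0$.
Thus $G|_C$ is a sum of copies of $\OO$ and $\OO(-1)$. Moreover $G_0=\pi_*G$
is locally free and its formation commutes with base change. The map
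$\pi^*G_0\longrightarrow G$ is therefore the inclusion of a subbundle, and the
quotient is a sum of copies of $\OO(-1)$ on each fibre. So there is a vector
bundle $G_1$ on $\PP^2$ and an exact sequence
\begin{equation}\label{fil}
0\longrightarrow\pi^*G_0\longrightarrow G\longrightarrow
(\pi^*G_1)(0,-1)\longrightarrow0 .
\end{equation}

We have $H^i(\PP^2,G_0(j))=H^i(a+qj,b)$. By Lemma \ref{coh} (1) and
(\ref{large}), this is zero if $i=1$ and $j$ is arbitrary, and also if $i=0$
and $j=-1$. By Horrocks' criterion $G_0$ is a sum of bundles $\OO(s)$ with
$s\leq0$. Hence $\Ext^i(\pi^*G_0,T)=0$ for $i>0$, by (\ref{v1}).

Next consider $G_1$. The relative canonical bundle of $\pi$ is $\OO(1,-2)$, so
$R^1\pi_*\OO(0,-2)=\OO(-1)$. Twisting (\ref{fil}) by $\OO(j,-1)$ and using
$R\pi_*\OO(0,-1)=0$, we find that
\[ H^i(\PP^2,G_1(j-1))=H^{i+1}(a+qj,b-q).\]
By (\ref{large}) this gives $H^0(\PP^2,G_1(-1))=0$. If $j\geq1$, then
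$a+qj\geq q-1$ and $b-q\geq-q-1$, so $H^2(a+qj,b-q)=0$ by Lemma \ref{coh} (3)
with the coordinates interchanged. If $j\leq-1$, the same group is Serre dual
to $H^1(-2-a-qj,\,q-2-b)$. Both entries are at least $-1$, so it is again
zero. Thus $H^1(\PP^2,G_1(j))=0$ unless $j=-1$.

A basis of $H^1(\PP^2,G_1(-1))=\Ext^1(\OO(1),G_1)$ defines an extension
\begin{equation}\label{univ}
0\longrightarrow G_1\longrightarrow G_2\longrightarrow\OO(1)^{\oplus h}
\longrightarrow0
\end{equation}
whose connecting map $\Bbbk^h\longrightarrow H^1(\PP^2,G_1(-1))$ is bijective.
Then $H^1(\PP^2,G_2(j))=0$ for all $j$, and $H^0(\PP^2,G_2(-1))=0$. So $G_2$
is also a sum of bundles $\OO(s)$ with $s\leq0$. From (\ref{univ}) we get
exact sequences
\[ \Ext^i((\pi^*G_2)(0,-1),T)\rightarrow\Ext^i((\pi^*G_1)(0,-1),T)
\rightarrow\Ext^{i+1}(\OO(1,-1),T)^{\oplus h}.\]
For $i>0$ the outer terms vanish by (\ref{v1}) and (\ref{v2}), and hence so
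does the middle term. Now (\ref{fil}) shows that $\Ext^i(G,T)=0$ for $i>0$.
\end{proof}

The next result plays the role of the computation of the Morita contexts in
[Mu, Section 5].

\begin{thm}\label{BC}
Let $W$ be $Y$ or $\PP^n$.\\
(1) Let $0\rightarrow E_0\rightarrow E_1\rightarrow\cdots\rightarrow
E_l\rightarrow0$ be an exact sequence of $\OO_W$-modules, each of which is a
finite direct sum of dominant line bundles. Then $E_0\rightarrow E_1$ has a
left inverse in $B(E_0,E_1)$.\\
(2) If $L$ is a dominant line bundle and $N$ is a nef line bundle on $W$, then
$L\prec N$.
\end{thm}

\begin{proof}
(1) Put $T=F^e_*E_0$. By the Key Lemma we can choose $e$ so that
$\Ext^i(F^e_*E_j,T)=0$ for all $j$ and all $i>0$. Let $I_j$ be the image of
$E_j$ in $E_{j+1}$, so that $I_0\cong E_0$ and $I_l=0$. The functor $F^e_*$ is
exact, so we have exact sequences
\[ 0\longrightarrow F^e_*I_{j-1}\longrightarrow F^e_*E_j\longrightarrow
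F^e_*I_j\longrightarrow0 .\]
By descending induction on $j$ we get $\Ext^i(F^e_*I_j,T)=0$ for $i>0$. In
particular the sequence with $j=1$ splits. By (\ref{B}) a splitting is the
required differential operator.

(2) Suppose $W=\PP^n$ and $N=\OO(c)$ with $c\geq0$. If $q\geq c+n+1$, then by
(\ref{Pn}) each of $\OO,\OO(-1),\ldots,\OO(-n)$ occurs in $F^e_*N$. For large
$e$ no other summands occur in $F^e_*L$, so $L\prec N$.

Suppose $W=Y$. If $a,b\geq-1$, we can apply (1) to the Koszul complex of
$u_0,u_1,u_2$,
\[ 0\rightarrow\OO(a,b)\rightarrow\OO(a+1,b)^{\oplus3}\rightarrow
\OO(a+2,b)^{\oplus3}\rightarrow\OO(a+3,b)\rightarrow0,\]
and to that of $y_0,y_1,y_2$. This gives
\begin{equation}\label{up}
\OO(a,b)\prec\OO(a+1,b),\qquad\OO(a,b)\prec\OO(a,b+1)\qquad(a,b\geq-1).
\end{equation}
Let $K$ be the kernel of $(u_0,u_1,u_2):\OO^{\oplus3}\longrightarrow\OO(1,0)$.
It has rank two and determinant $\OO(-1,0)$. The vector $(y_0,y_1,y_2)$ spans
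a subbundle $\OO(0,-1)$ of $K$, so there is an exact sequence
\[ 0\longrightarrow\OO(a,b-1)\longrightarrow K(a,b)\longrightarrow
\OO(a-1,b+1)\longrightarrow0 .\]
If $a,b\geq0$, both outer terms are dominant. The Key Lemma then gives
$\Ext^1(F^e_*\OO(a+1,b),F^e_*(K(a,b)))=0$ for large $e$. Hence the surjection
$F^e_*\OO(a,b)^{\oplus3}\longrightarrow F^e_*\OO(a+1,b)$ splits. Together with
the symmetric argument this shows that
\begin{equation}\label{down}
\OO(a+1,b)\prec\OO(a,b),\qquad\OO(a,b+1)\prec\OO(a,b)\qquad(a,b\geq0).
\end{equation}
For large $c$ we now have $L\prec\OO(c,c)$ by (\ref{up}), and
$\OO(c,c)\prec N$ by (\ref{down}).
\end{proof}

\section{Proof of the Main Theorem.}\label{pf}

We first carry Theorem \ref{BC} over to inseparable covers. Let $V$,
$L_1,\ldots,L_m$ and $R(\bk)$ be as in Section \ref{ZA}.

\begin{thm}\label{trans}
Let $W$ be $Y$ or $\PP^n$, and let $f:V\longrightarrow W$ be a bijective
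morphism. Assume that $f_*L(\bi)$ is a direct sum of dominant line bundles for
every $\bi\geq\bk$. Then\\
(1) $R(\bk)$ is split,\\
(2) if one of the line bundles in $f_*L(\bk)$ is nef, then $R(\bk)$ is Morita.
\end{thm}

\begin{proof}
(1) Fix $\bi\geq\bk$ and $r$, and let $s_1,\ldots,s_l$ be a basis of
$S_{\be_r}$. These sections have no common zero, so their Koszul complex
\[ 0\longrightarrow L(\bi)\longrightarrow L(\bi+\be_r)^{\oplus l}
\longrightarrow\cdots\longrightarrow L(\bi+l\be_r)\longrightarrow0\]
is exact. As $f$ is finite, the direct image of this complex is exact, and
Theorem \ref{BC} (1) applies to it. By Lemma \ref{same} the resulting left
inverse is a differential operator on $V$. Its components
$P_\nu\in B(\bi,\bi+\be_r)$ satisfy $\sum P_\nu s_\nu=1$, which is
(\ref{split}).

(2) Let $\bi,\bj\geq\bk$. Theorem \ref{BC} (2) gives
$f_*L(\bi)\prec f_*L(\bk)$, so $L(\bi)\prec L(\bk)$ by Lemma \ref{same}. Also
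$L(\bk)\prec L(\bj)$ by (\ref{split2}). Hence $L(\bi)\prec L(\bj)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Smoothness was shown in Section \ref{cov}, and (3) is Lemma \ref{nonhom}. Take
$V=X$, $L_1=\OO_X(1,0)$ and $L_2=\OO_X(0,1)$, and write $L=L(\bk)$ with
$\bk=(a,b)$.

(1) If $L$ is dominant, then so is $L(\bi)$ for all $\bi\geq\bk$. By Lemma
\ref{push} and Theorem \ref{trans}, $R(\bk)$ is split. The vanishing follows
from Theorem \ref{crit}.

For the converse we use an obstruction found in [L2, Theorem 0.2]. Suppose $L$
is not dominant. By (\ref{dom}) either $b\leq-2$ or $a\leq d-3$. In the first
case $L$ has nonzero $H^1$ on every fibre of $\pi_1$. In the second it has
nonzero $H^1$ on every fibre $C_y$ of $\pi_2$, since $H^1(C_y,\OO(a))$ is dual
to $H^0(C_y,\OO(d-3-a))$. The fibres are curves, so $R^1$ commutes with base
change, and $R^1\pi_*L\neq0$ for one of the projections $\pi$. Choose an
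affine open subset $A$ of $\PP^2$ on which $R^1\pi_*L$ is nonzero, and let
$\iota$ be the inclusion of $\pi^{-1}(A)$ in $X$. This is an affine morphism.
The sheaf $\iota_*\iota^*L$ is a $\DD_L$-module, and
\[ H^1(X,\iota_*\iota^*L)=H^1(\pi^{-1}(A),L)=H^0(A,R^1\pi_*L)\neq0 .\]

(2) If $L$ is dominant and nef, then $R(\bk)$ is split and Morita by Lemma
\ref{push} and Theorem \ref{trans}. So $X$ is $\DD_L$-affine by Theorem
\ref{crit}. Conversely suppose that $X$ is $\DD_L$-affine. Then $L$ is
dominant by (1). If $a<0$ or $b<0$, then $L$ has negative degree on every
curve in the fibres of one of the projections. Hence the $\DD_L$-module $L$
has no nonzero global section, a contradiction. So $L$ is nef. Finally $\OO_X$
is nef, and by (\ref{dom}) it is dominant exactly when $d\leq2$.
\end{proof}

\begin{proof}[Proof of the Corollary]
The three forms in (\ref{tri}) define a bijection from $\Bbbk^3$ to itself,
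since $d$th roots are unique and we can solve for $x_2,x_1,x_0$ in turn. As
every scalar is a $d$th power, $g$ is a bijective morphism. On the chart
$x_2=1$ it is given by $(x_0,x_1)\mapsto(x_0^d+x_1,x_1^d)$, so its
differential is nonzero.

(1) Equation (\ref{ex}) is the case $p=d=2$. By the Main Theorem it defines a
smooth $\DD$-affine threefold $X$ which is not homogeneous.

Let $V=X\times\PP^n$ with $n\geq1$, and take for $L_1,L_2,L_3$ the pullbacks
of the three hyperplane bundles. By Theorem \ref{trans}, the algebras $R(0)$
for $X$ and for $\PP^n$ are split and Morita. Both conditions are identities
between differential operators. Taking external tensor products of these
identities shows that $R(0)$ for $V$ is split and Morita. So $V$ is
$\DD$-affine by Theorem \ref{crit}.

Now let $V$ be $X$ or $X\times\PP^n$. Its anticanonical bundle is $\OO(1,2)$
or $\OO(1,2,n+1)$. An irreducible curve of anticanonical degree one is
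therefore a line in one of the conics $C_y$, lying over a single point of
$\PP^n$ in the second case. If $y_0\neq0$, the partial derivatives of the
equation of $C_y$ vanish simultaneously only at $(1:0:0)$, which is not on
$C_y$. So $C_y$ is smooth. If $y_0=0$, then $C_y$ is a double line. Thus the
union of the curves of anticanonical degree one is the divisor $y_0=0$. It is
preserved by all automorphisms, so $V$ is not homogeneous. The normal bundle
of such a line has degree $1-2=-1$ and is a quotient of the restriction of
$T_V$. So $T_V$ is not nef.

(2) Take $g$ as in (\ref{tri}), with $d=p^r\geq3$. Then $X_g$ is not
homogeneous, and it is $\DD_L$-affine for $L=\OO(d-2,0)$. Its anticanonical
bundle $\OO(3-d,2)$ is not ample. Different values of $d$ give nonisomorphic
threefolds, because $3-d$ and $2$ are the coordinates of this bundle with
respect to the primitive generators of the nef cone.
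\end{proof}

\section{Concluding remarks.}

When $g$ is a power of the Frobenius map, $X_g$ is the quotient of $SL_3$ by a
nonreduced parabolic subgroup scheme. It is one of the varieties of
unseparated flags of Haboush and Lauritzen [HL], and Lauritzen observed that
such varieties can fail to be $\DD$-affine. For $d=2$ it is the wild conic
bundle $\sum x_i^2y_i=0$ which appears in [MS], and the Main Theorem shows
that this one is $\DD$-affine. The threefold (\ref{ex}) is a deformation of it
along which $g$ remains bijective.

Theorem \ref{trans} also gives an example of Picard number one. Let $p=2$, and
let $\Lambda$ be the Grassmannian of Lagrangian subspaces of a six dimensional
symplectic space with symplectic basis $v_1,v_2,v_3,w_1,w_2,w_3$. For
$I\subseteq\{1,2,3\}$ let $z_I$ be the Pl\"ucker coordinate belonging to
$\{v_i\,|\,i\notin I\}\cup\{w_i\,|\,i\in I\}$. Let $Z\subset\Lambda$ be the
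hyperplane section $z_\emptyset=z_{123}$. This choice is suggested by the work
of Maccan [Ma], who found a hyperplane section of $\Lambda$ which is
homogeneous under $G_2$ with nonreduced stabilizers. We therefore claim only
that $Z$ is not a flag variety.

\begin{thm}\label{five}
The variety $Z$ is a smooth $\DD$-affine fivefold of Picard number one, and it
is not a flag variety.
\end{thm}

\begin{proof}
We use the following standard facts. The variety $\Lambda$ has dimension $6$,
degree $16$ and canonical bundle $\OO(-4)$. It is covered by the eight charts
$z_I\neq0$. We have $H^i(\Lambda,\OO(j))=0$ for $0<i<6$ and all $j$, by
Kempf's theorem for $j\geq0$ and by [MR] for $j<0$.

The chart $z_\emptyset=1$ is the space of symmetric $3\times3$ matrices
$(a_{ij})$, and the $z_I$ are the principal minors. As $p=2$ we have
\[ z_i=a_{ii},\quad z_{ij}=a_{ii}a_{jj}+a_{ij}^2,\quad
z_{123}=a_{11}a_{22}a_{33}+a_{11}a_{23}^2+a_{22}a_{13}^2+a_{33}a_{12}^2 .\]
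So the $z_I$ map $\Lambda$ to the quadric
\begin{equation}\label{Q}
z_\emptyset z_{123}+z_1z_{23}+z_2z_{13}+z_3z_{12}=0,
\end{equation}
and this map is bijective over the chart $z_\emptyset\neq0$. Interchanging
$v_i$ and $w_i$ is a symplectic transformation, and it replaces $I$ by its
symmetric difference with $\{i\}$. These transformations preserve (\ref{Q})
and permute the charts transitively, so the map is bijective everywhere. On
$Z$ equation (\ref{Q}) expresses $z_\emptyset^2$ in terms of the six
coordinates $z_i,z_{ij}$. Hence these coordinates define a bijective morphism
$f:Z\longrightarrow\PP^5$ with $f^*\OO(1)=\OO_Z(1)$.

On the charts with $|I|=1$ or $2$, the symmetries above and a permutation of
the indices turn the equation of $Z$ into $a_{33}=a_{11}a_{22}+a_{12}^2$,
which is smooth. On the other two charts it becomes $\det(a_{ij})=1$. The
partial derivatives with respect to the diagonal entries are
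$z_{23},z_{13},z_{12}$, and by (\ref{Q}) these cannot all vanish when the
determinant is $1$. So $Z$ is smooth. It is irreducible of Picard number one,
because $f$ is a finite purely inseparable homeomorphism.

The restriction sequence gives $H^i(Z,\OO(j))=0$ for $0<i<5$ and all $j$. By
Horrocks' criterion $f_*\OO_Z$ is a sum of line bundles $\OO(c)$. Since
$\omega_Z=\OO_Z(-3)$ we have $H^5(Z,\OO_Z)=0$, so every $c$ is at least $-5$.
Since $H^0(Z,\OO_Z)\neq0$, some $c$ is nonnegative. Thus Theorem \ref{trans}
applies with $L_1=\OO_Z(1)$ and $\bk=0$, and $Z$ is $\DD$-affine by Theorem
\ref{crit}.

The flag varieties of dimension five and Picard number one are $\PP^5$, the
quadric, and the adjoint variety of $G_2$. Their anticanonical degrees are
$6^5$, $2\cdot5^5$ and $18\cdot3^5$, whereas that of $Z$ is $16\cdot3^5$.
\end{proof}

Two questions are left open. For odd $p$, the Main Theorem shows that $X_g$ is
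$\DD$-affine only when $d=1$, since $d$ is a power of $p$. So the untwisted
question may still have a positive answer in odd characteristic. Secondly,
each of our examples admits a bijective morphism to a flag variety. We do not
know whether this is true of every smooth projective $\DD$-affine variety in
positive characteristic.

\end{document}
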